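\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\CC}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\MM}{\mathcal M}
\newcommand{\OO}{\mathcal O}
\newcommand{\XX}{\mathcal X}
\newcommand{\BB}{\mathcal B}
\newcommand{\DD}{\mathfrak D}
\newcommand{\ot}{\otimes}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fun}{Fun}
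\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hg}{Hg}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\uHom}{\underline{\mathrm{Hom}}}
\newcommand{\uEnd}{\underline{\mathrm{End}}}

\title[Noncommutative abelian threefolds]{Heisenberg groupoids without
lagrangians and noncommutative abelian threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Let $X$ be a complex abelian variety with a symplectic biextension $L$.
Polishchuk \cite{Po} introduced the Heisenberg groupoid of $(X,L)$. For
each lagrangian abelian subvariety $Y\subset X$ he constructed a
representation of it on a twisted derived category of $X/Y$, and he
proved that these representations are all equivalent. Together with
Orlov's converse \cite{Or} (see \cite{LLT} for the twisted case), this
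classifies the twisted derived categories of abelian varieties: they
correspond to the pairs $(X,L)$ that contain a lagrangian subvariety.
However, $X$ need not contain one, and may even be simple. In this paper
we construct the representation in the absence of lagrangians, for
$\dim X\le 6$.

Call a representation $\CC$ of the Heisenberg groupoid a {\it
Schr\"odinger representation} if the convolution category of the
groupoid is identified by its action with the category of all
endofunctors of $\CC$. Such a $\CC$ is a smooth and proper Calabi--Yau
category of dimension $n=\frac12\dim X$, and $X$ is the identity
component of its group of autoequivalences. We regard it as a {\it
noncommutative abelian variety} of dimension $n$. The condition that
replaces the existence of a lagrangian is numerical. The class $c_1(L)$
is a symmetric bilinear form on $H_1(X,\Z)$, and we call $(X,L)$ {\it
balanced} if this form has signature zero for $(X,L)$ and for all its
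conjugates under $\Aut(\C)$. Our main result (Theorems \ref{main} and
\ref{class}) is the following.

\smallskip
{\it Every balanced symplectic abelian variety of dimension at most six
has a Schr\"odinger representation, unique up to equivalence.
Noncommutative abelian threefolds with nonzero central charge, up to
equivalence, are in bijection with balanced symplectic abelian sixfolds,
up to isomorphism.}
\smallskip

The central charge is defined in Section 3; for an ordinary abelian
variety it is $\int e^{-B-i\omega}\ch$. In particular, every imaginary
quadratic field gives a nine-parameter family of smooth and proper
$3$-Calabi--Yau categories whose very general member is not the twisted
derived category of any smooth proper variety.

Noncommutative abelian surfaces were constructed by Bayer, Perry,
Pertusi and Zhao by deforming Kummer K3 surfaces (see \cite[Example
3.20]{Pe}), so the new case is $n=3$. Formal and analytic noncommutative
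tori exist in all dimensions \cite{BBP}, \cite{AB}, but they are not
expected to have a compact generator in general. The geometric input of
our proof is due to Markman \cite{Ma}. He used ideal sheaves of unions
of genus $3$ curves, their exterior products transported to
$Y\times\hat Y$, and the semiregularity theorem (see also \cite{Pr}) to
prove that the Weil classes on split abelian sixfolds are algebraic.
We take the exterior product of his sheaf with its own dual and observe
that it is an {\it algebra} for convolution. We deform the algebra and
obtain the new category from its modules. The determinant of this
algebra is ample, which forces the obstructions to vanish with no appeal
to semiregularity. Isogenies then carry the result from an open set of
moduli to every point.

We expect the existence theorem to hold in all dimensions, but we do not
prove it for $\dim X\ge 8$; see the remark at the end of Section 5. Nor
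do we exclude Schr\"odinger representations with zero central charge for
unbalanced $X$. All varieties are over $\C$.

\section{Balanced biextensions}

Let $X$ be an abelian variety, $V=H_1(X,\Q)$, and let $I$ be the complex
structure on $V_\R$. A biextension $L$ of $X^2$ is {\it skew-symmetric}
if it is trivial on the diagonal. By the Appell--Humbert theorem, $c_1$
identifies these biextensions with the even $I$-invariant symmetric
bilinear forms $(\ ,\ )$ on $H_1(X,\Z)$. We always assume that the form
is nondegenerate, so that the associated homomorphism
$\psi:X\to\hat X$ is an isogeny. The pair $(X,L)$ is {\it symplectic} if
$\psi$ is an isomorphism. An {\it isogeny of pairs} is an isogeny
$\pi:X'\to X$ with $L'=(\pi\times\pi)^*L$. We say that $V$ is {\it
split} if it is a sum of hyperbolic planes.

\begin{defi}
The pair $(X,L)$ is {\it balanced} if for every $\tau\in\Aut(\C)$ the
form of $(X^\tau,L^\tau)$ has signature zero.
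\end{defi}

For instance, $A\times\hat A$ with its standard biextension is balanced.
If $(X,L)$ is symplectic and balanced, then $\dim X$ is even, and $V$ is
split by the classification of indefinite unimodular lattices.

Call $a\in\End(X)_\Q$ {\it positive} if it is skew-adjoint and
$(aIx,x)>0$ for all $x\ne0$. Up to a universal sign, the positive
elements are the $\psi^{-1}\phi$ with $\phi$ a rational polarization.
For positive $a$ the operator $aI$ is self-adjoint for the definite form
$(aIx,y)$. Hence $a$ is semisimple with nonzero purely imaginary
eigenvalues. Let $W\subset V_\C$ be the sum of its eigenspaces
$V_\lambda$ with $\operatorname{Im}\lambda>0$. Then $W$ is isotropic and
$V_\C=W\oplus\ov W$. The real operator $J$ equal to $i$ on $W$ and to
$-i$ on $\ov W$ satisfies $(JIx,x)>0$ for $x\neq 0$. The Hodge group
$\Hg(X)\subset SO(V)$, which is the smallest $\Q$-subgroup containing
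the circle $e^{tI}$, preserves $W$.

\begin{lem}\label{bal}
Let $a$ be positive. Then $(X,L)$ is balanced if and only if $\Hg(X)$
acts trivially on $\det W$.
\end{lem}

\begin{proof}
Let $m_\lambda$ be the multiplicity of $\lambda$ as an eigenvalue of $a$
on $\Lie X=(V_\R,I)$. On this eigenspace $aI=i\lambda$, so the form is
definite there, with the sign of $-\operatorname{Im}\lambda$. The same
applies to $X^\tau$ and $a^\tau$. Thus the signature of $X^\tau$
vanishes if and only if
$$s(\tau)=\sum_\lambda m_\lambda\operatorname{sign}\operatorname{Im}
\tau(\lambda)$$
does. The circle acts on $\det V_\lambda$ with weight
$m_\lambda-m_{-\lambda}$, hence on $\det(\tau^{-1}W)$ with weight
$s(\tau)$. The group of elements which preserve all the conjugates of
$W$ and have determinant $1$ on each is defined over $\Q$, and the lemma
follows.
\end{proof}

Let $S$ be the spinor module of the Clifford algebra of $V_\C$, and let
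$\Omega,\ov\Omega\subset S$ be the lines annihilated by $W$ and $\ov W$.
Let $\tilde G$ be the identity component of the preimage of $\Hg(X)$ in
$\mathrm{Spin}(V)$. It acts on $\Omega$ and $\ov\Omega$ by square roots
of $(\det W)^{\pm1}$. So $(X,L)$ is balanced if and only if $\tilde G$
acts trivially on $\Omega$.

\begin{prop}\label{weil}
Suppose that $\dim X=6$, $V$ is split and $(X,L)$ is balanced. Then there
is a positive $a$ such that $a^2=-d$ for an integer $d>0$.
\end{prop}

\begin{proof}
We use the geometry of spinors in dimension twelve, as in \cite{Ig} and
\cite{Ma}. Start with any positive element. The lines $\Omega$ and
$\ov\Omega$ lie in the same half-spin representation $S^+$. It is
defined over $\Q$ and has an invariant symplectic form, which pairs
these two lines. Define an equivariant quadratic map
$\mu:S^+\to\mathfrak{so}(V)$ by
$\operatorname{tr}(\mu(v)\xi)=\langle\xi v,v\rangle$.

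Let $v=\omega+\omega'$ with $\omega\in\Omega$ and $\omega'\in\ov\Omega$
nonzero. Then $\mu(v)$ commutes with $SL(W)$, so it is a multiple of
$J$. It is nonzero, as
$\langle Jv,v\rangle=\pm6i\langle\omega,\omega'\rangle$. The
$\mathrm{Spin}(V_\C)$-translates of such vectors are dense in
$S^+=\bigwedge^{ev}\ov W$, because the tangent spaces to the cone of
pure spinors at $\omega$ and $\omega'$ are
$\bigwedge^0\oplus\bigwedge^2$ and $\bigwedge^4\oplus\bigwedge^6$.
Therefore $\mu(v)^2$ is a scalar for every $v\in S^+$.

The real vector $v_0=\omega+\ov\omega$ is fixed by $\tilde G$, so it is
a limit of rational vectors $v$ fixed by $\tilde G$. For these, $\mu(v)$
commutes with $\Hg(X)$ and thus lies in $\End(X)_\Q$. If $v$ is close to
$v_0$, then one of $\pm\mu(v)$ is positive. It remains to rescale it.
\end{proof}

Such an $a$ makes $V$ a vector space over $k=\Q(\sqrt{-d})$, and
$(\ ,\ )$ is the trace of a Hermitian form. An isotropic vector spans an
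isotropic $k$-line. Splitting off hyperbolic planes and using Witt
cancellation, we see that the Hermitian form is hyperbolic. So the triple
$(V,(\ ,\ ),a)$ depends only on $d$.

Let $\DD_d$ be the set of orthogonal complex structures $I$ on $V_\R$
which commute with $a$ and satisfy $(aIx,x)>0$. It is the
nine-dimensional domain $U(3,3)/(U(3)\times U(3))$ of abelian sixfolds
of Weil type. We shall use two of its properties.
\begin{itemize}
\item[(D1)] Every orbit of the rational unitary group in $\DD_d$ is
dense. Indeed, by the Cayley transform this group is dense in $U(3,3)$.
\item[(D2)] Every nonempty open subset of $\DD_d$ spans
$\mathfrak{su}(3,3)\subset\End(V_\R)$. Indeed, by analyticity it has the
same span as $\DD_d$, and that span is a nonzero ideal.
\end{itemize}

\section{Schr\"odinger representations}

By a category we mean a presentable stable $\C$-linear
$\infty$-category. Functors are $\C$-linear and preserve colimits. We
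write $\D(Z)$ for the quasi-coherent derived category of $Z$, and $\Vect$
for that of a point. If $\MM$ is compactly generated, then
$\End(\MM)=\MM\ot\MM^\vee$. It is {\it smooth} if the identity functor is
compact, and {\it proper} if $\Ext^*$ between compact objects is
finite-dimensional. For this formalism see \cite[Ch.~1]{GR}.

A {\it Heisenberg groupoid} of $(X,L)$ is a group stack $G$ which is a
central extension of $X$ by $B\Gm$ with commutator $L$. A biextension
$P$ gives the groupoid $H(X,P)$ of \cite{Po}, with objects $T_x$ and
product $T_xT_{x'}=P_{x,x'}T_{x+x'}$. Its commutator is
$P\ot\sigma^*P^{-1}$, where $\sigma$ exchanges the factors. Not every
$L$ has this form, so we need the following lemma.

\begin{lem}\label{gr}
Every pair $(X,L)$ has a Heisenberg groupoid $G$, unique up to
isomorphism. For sufficiently divisible even $N$ one has
$[N]^*G\simeq H(X,L^{N^2/2})$.
\end{lem}

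\begin{proof}
Given $G$, its gerbe becomes trivial after pull-back by some $[N]$,
since the Brauer group is a quotient of $H^2(X,\Q/\Z)$. The product is
then given by a line bundle $P$ on $X^2$ trivialized along the axes.
By the theorem of the cube $P$ is a biextension, and the normalized
associator is unique. The biextension $P\ot L^{-N^2/2}$ is symmetric,
hence is the coboundary of a line bundle on $X$ \cite[\S23]{Mu}. Changing
the trivialization of the gerbe by this line bundle proves the second
assertion.

Now put $G'=H(X,L^{N^2/2})$ and $\Gamma=X[N]$. To descend $G'$ along
$[N]$ is to lift $\Gamma\subset X$ to a braided monoidal functor from
$\Gamma$ to the Drinfeld centre of $G'$; the descended groupoid is
$G'/\Gamma$. The part of the centre over $\Gamma$ is a braided
categorical group with $\pi_0=\Gamma$ and $\pi_1=\C^*$. By
\cite[\S3]{JS} it is determined by the quadratic form $q$ of
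self-braidings. A lifting exists if $q=1$, and it is unique up to
isomorphism because $\Ext^1(\Gamma,\C^*)=0$. The value $q(\gamma)$
compares at $(\gamma,\gamma)$ the trivializations of $L^{N^2/2}$ over
$\Gamma\times X$ and over $X\times\Gamma$. Hence it is the $N/2$-th power
of the Weil pairing $e_N(L)(\gamma,\gamma)$. For $\gamma=\lambda/N$ this
is $e^{\pi i(\lambda,\lambda)}=1$.
\end{proof}

Let $\HH=\HH(X,L)$ be the derived category of sheaves on $X$ twisted by
the gerbe $G$, with the convolution product. For $H(X,P)$ this is
$\D(X)$ with
$$K*K'=m_*(P\ot(K\boxtimes K')),$$
where $m$ is the addition. The unit is the skyscraper $\delta_0$. A {\it
representation} of $G$ is a compactly generated $\HH$-module category.
We write $T_x$ for the action of the skyscraper at $x$. Conjugation by
$T_x$ acts on $\HH$ as the tensor product with $\psi(x)\in\Pic^0(X)$.

Since $X$ is smooth and proper, the compact objects of $\HH$ are closed
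under $*$ and have duals, that is, $\HH$ is rigid. We use the following
standard consequences \cite[Ch.~1, \S\S8--9]{GR}. Tensor products of
compactly generated modules over $\HH$ are compactly generated. For a
compact object $F$ of a representation $\MM$, the formula
$$\RHom(K,\uHom(F,F'))=\RHom(KF,F')$$
defines an $\HH$-linear functor $\uHom(F,-):\MM\to\HH$, and
$B=\uEnd(F)$ is an algebra in $\HH$. If this functor is conservative,
then $\MM$ is the category of right $B$-modules. In that case
$\Phi\mapsto\uHom(F,\Phi F)$ identifies the category $\End_\HH(\MM)$ of
intertwining functors with the category of $B$-bimodules.

\begin{lem}\label{azu}
Let $(X,L)$ be symplectic. For every representation $\MM$ the natural
functor $\HH\ot\End_\HH(\MM)\to\End(\MM)$ is an equivalence.
\end{lem}

\begin{proof}
First we show that the two-sided action $\HH\ot\HH^{rev}\to\End(\HH)$ is
an equivalence. Both sides are twisted derived categories of $X^2$. The
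functor is linear over $X$, where the coordinate $u\in X$ is the sum of
the coordinates on the left and their difference on the right.
\'Etale locally in $u$ choose a lifting $g_u\in G$. This trivializes both
gerbes, and the identity $g_x\,g_z\,(g_x^{-1}g_u)=L_{x,z}\,g_zg_u$ shows
that our functor is the Fourier--Mukai transform with kernel $L_{x,z}$.
It is an equivalence because $\psi$ is an isomorphism.

Next, the evaluation $\HH^\vee\ot_{\End(\HH)}\HH\to\Vect$ becomes an
equivalence after tensoring with $\HH$. Since $\Vect$ is a retract of
$\HH$ or of $\HH\ot\HH^\vee$, it is itself an equivalence. (For the
latter retraction take the untwisted structure sheaf of the diagonal in
$X^2$ and the fibre at a point. This gives the identity of $\Vect$ as a
direct summand of a composite $\Vect\to\HH\ot\HH^\vee\to\Vect$.)
Let us spell out why a direct summand suffices. The evaluation is a
functor between compactly generated categories which preserves compact
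objects, because $\HH$ is proper. Tensoring it with $\HH$ tensors the
cones of its unit and counit of adjunction with the identity of $\HH$,
and this cannot kill a nonzero functor.

Thus $\HH$ is a Morita equivalence between $\HH\ot\HH^{rev}$ and
$\Vect$. In other words, every $\HH$-bimodule $\mathcal N$ is equivalent
to $\HH\ot\Fun_{\HH\text{-}\HH}(\HH,\mathcal N)$. Take
$\mathcal N=\End(\MM)$.
\end{proof}

\begin{defi}
Let $(X,L)$ be symplectic. A representation $\CC$ is a {\it
Schr\"odinger representation} if $\HH\to\End(\CC)$ is an equivalence.
\end{defi}

The basic example is $\CC=\D(A)$ for $X=A\times\hat A$, with
$T_{(y,\xi)}F=\xi\ot t_y^*F$. Here $\HH\to\D(A\times A)$ is a partial
Fourier--Mukai transform followed by an automorphism of $A\times A$.

\begin{prop}\label{schr}
Let $\CC$ be a Schr\"odinger representation for $(X,L)$.

(a) The category $\CC$ is smooth and proper, $\dim X=2n$ is even, the
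Serre functor is $[n]$, and $HH^*(\CC)=\bigwedge^*\Lie X$.

(b) $\End_\HH(\CC)=\Vect$, and every Schr\"odinger representation for
$(X,L)$ is equivalent to $\CC$.

(c) The category $\CC$ determines $(X,L)$, and there is an exact sequence
$$1\to X(\C)\times\Z\to\Aut(\CC)\to\Aut(X,L)\to1.$$

(d) If $X$ is simple, then $\CC$ is not the twisted derived category of
a smooth proper variety.
\end{prop}

\begin{proof}
(a) The identity functor is the compact object $\delta_0$. This gives
smoothness and the formula for $HH^*$. The category
$\CC\ot\CC^\vee\simeq\HH$ is proper with Serre functor $[\dim X]$. By
the K\"unneth formula $\CC$ is proper, and the exterior product of the
Serre kernels of $\CC$ and $\CC^\vee$ is $\delta_{(0,0)}[\dim X]$. Hence
the Serre functor of $\CC$ is a shift $[n]$. That of $\CC^\vee$ is then
$[n]$ as well, so $2n=\dim X$.

(b) By Lemma \ref{azu} we have $\HH\ot\End_\HH(\CC)=\HH$. The argument
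in the second paragraph of its proof applies to the proper category
$\CC$ and shows that $\CC^\vee\ot_\HH\CC=\Vect$. So $\CC$ is a Morita
equivalence between $\HH$ and $\Vect$, and $\End_\HH(\CC)=\Vect$. If
$\CC'$ is another Schr\"odinger representation, then
$\CC'=\CC\ot\mathcal E$, where $\mathcal E=\CC^\vee\ot_\HH\CC'$ is
invertible and compactly generated. Over an algebraically closed field
such a category is equivalent to $\Vect$ \cite[\S2]{To}.

(c) Being a skyscraper is an open condition on a perfect complex. Hence
$G$ is an open connected subgroup of the group stack of autoequivalences
of $\CC$, and so is its identity component. This recovers $(X,L)$ and
defines the map to $\Aut(X,L)$. An automorphism of $(X,L)$ lifts to $G$
by Lemma \ref{gr}, and then to $\CC$ by (b). An automorphism of $G$ which
is trivial on $X$ and on $B\Gm$ is given by an element of
$\Pic^0(X)=\psi(X)$, so it is inner. Thus an element of the kernel
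becomes intertwining after composition with some $T_x$. By (b) it is
then a shift.

(d) Suppose $\CC=\D(Z,\alpha)$. Then $\dim Z=n$. For a skyscraper $F$ on
$Z$, the map $x\mapsto T_xF$ is a morphism from a neighbourhood of $0$
in $X$ to $Z$. Its fibre through $0$ contains a curve. As $X$ is simple,
this curve generates $X$, so $T_xF\simeq F$ for all $x$. The nonzero
object $K=\RHom(F,-)\ot F$ of $\HH$ therefore satisfies
$T_xK\simeq K\simeq KT_x$. Its support is all of $X$, and
$K\ot\xi\simeq K$ for all $\xi\in\Pic^0(X)$. Taking the determinant of a
cohomology sheaf of $[N]^*K$ of positive rank, we get a contradiction.
\end{proof}

\section{Central charges and isogenies}

For compact $K\in\HH$ define $\ch(K)\in H^*(X,\Q)$ by requiring that
$[N]^*\ch(K)$ be the Chern character of $[N]^*K$, which is untwisted by
Lemma \ref{gr}. The choices change $[N]^*K$ only by $\Pic^0$, so this is
well defined. Riemann--Roch, applied after pull-back by $[N]$, shows
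that $\ch$ takes convolution to the product
$$e*e'=m_*\bigl(\exp(c_1(L)/2)\cdot(e\boxtimes e')\bigr).$$
The same holds for families of objects.

Identify $H^*(X,\Q)$ with $H_*(X,\Q)=\bigwedge V$. Then $*$ is the
exterior product up to terms of lower degree, and $x*x=\pm(x,x)/2$ for
$x\in V$, with a universal sign. So this algebra is the Clifford algebra
$\Cl(V)$, and we regard $\ch(K)$ as an operator on $S$. An isogeny of
pairs $\pi$ identifies the Clifford algebras, and
\begin{equation}\label{chpi}
\ch(\pi_*K)=\ch(K),\qquad \ch(\pi^*K)=\deg\pi\cdot\ch(K).
\end{equation}
For positive $a$ let $\Pi_a$ be the projection of
$S=\bigwedge\ov W\cdot\Omega$ onto $\Omega$.

\begin{defi}
A compact object $F$ of a representation is {\it charged} if $\uEnd(F)$
is compact and $\Pi_a\ch\uEnd(F)\ne0$ for some positive $a$. A
representation has {\it nonzero central charge} if it contains a charged
object.
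\end{defi}

\begin{rem}
The name comes from the case of $\D(A)$. There $S=H^*(A,\C)$, the image
of $\ch\uEnd(F)$ is spanned by $\ch(F)$, and $\Pi_a$ is given by the
functional $\int e^{-B-i\omega}(-)$ for a complexified ample class. We
shall not use this.
\end{rem}

In a Schr\"odinger representation, Serre duality gives
\begin{equation}\label{inner}
\uHom(F,F')=\RHom(F,-)[n]\ot F'\quad\text{in }\End(\CC)=\HH.
\end{equation}

\begin{prop}\label{nec}
Let $F$ be a compact object of a Schr\"odinger representation. Then the
operator $c=\ch\uEnd(F)$ has rank at most one. If $F$ is charged, then
$(X,L)$ is balanced.
\end{prop}

\begin{proof}
Put $B=\uEnd(F)$. By (\ref{inner}) we have
$B*K*B=\RHom(F,KF)[n]\ot B$, functorially in $K$. Apply this to the
family of skyscrapers $\delta_{Nx}$, $x\in X$. The K\"unneth components
of its Chern character span $H^*(X,\Q)$. Hence $c*e*c\in\Q c$ for all
$e\in\Cl(V)$, so $c$ has rank at most one.

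Since $c$ is a Hodge class, it commutes with $\tilde G$. If $c\ne0$, it
follows that $gc=\chi(g)c$ for a character $\chi$ of $\tilde G$ defined
over $\Q$. The centre of a Hodge group is compact over $\R$, so
$\chi=1$. Also $\Pi_a$ commutes with $\tilde G$. Thus $\Pi_ac\ne0$
implies that $\tilde G$ acts trivially on $\Omega$, and Lemma \ref{bal}
applies.
\end{proof}

The next notion makes sense for pairs which are not symplectic, and it
behaves well under isogenies.

\begin{defi}
A representation $\MM$ is {\it finite} if it has a charged object and
$\End_\HH(\MM)$ is equivalent, as a category, to $\Vect^r$ for some $r$.
\end{defi}

\begin{prop}\label{extract}
If $(X,L)$ is symplectic and has a finite representation, then it has a
Schr\"odinger representation with a charged object.
\end{prop}

\begin{proof}
Let $\MM$ be finite. The graded endomorphism algebra of the identity in
$\End_\HH(\MM)\simeq\Vect^r$ is graded commutative and is a product of
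matrix algebras, so it is $\C^s$. Its idempotents decompose $\MM$ into
subrepresentations. If $F=\bigoplus F_i$ is the corresponding
decomposition of a charged object, then
$\uEnd(F)=\bigoplus\uEnd(F_i)$, so some $F_i$ is charged. Passing to
this summand, we may assume $s=1$.

By Lemma \ref{azu} the identity functor of $\MM$ is now compact and
$HH^*(\MM)=\bigwedge^*\Lie X$. The K\"unneth formula gives
$HH^0(\MM\ot\MM^\vee)=\C$. The same lemma gives
$\MM\ot\MM^\vee\simeq\HH^r$. Hence $r=1$, and $\HH\to\End(\MM)$ is an
equivalence.
\end{proof}

\begin{prop}\label{isog}
Let $\pi:(X',L')\to(X,L)$ be an isogeny of pairs. Then one of the two
pairs has a finite representation if and only if the other does.
\end{prop}

\begin{proof}
By Lemma \ref{gr} we may take $G'=\pi^*G$. Then $\pi_*:\HH'\to\HH$ is
monoidal, with right adjoint $\pi^*$. Let $\Gamma=\ker\pi$, and identify
its character group $\hat\Gamma$ with $\ker\hat\pi\subset\Pic^0(X)$.

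Let $\MM$ be a finite representation of $G$. The group $X$ acts on
$\End(\MM)$ by conjugation. The categories of $X$-equivariant and of
$X'$-equivariant objects are $\End_\HH(\MM)$ and $\End_{\HH'}(\MM)$.
The second one decomposes according to the characters
$\chi\in\hat\Gamma$. The summand of $\chi$ consists of the objects which
are $X$-equivariant up to the multiplicative line bundle $\chi$. If
$\psi(y_\chi)=\chi$, then $T_{y_\chi}$ is an invertible object of the
summand of $\chi^{\pm1}$. Hence
\begin{equation}\label{up}
\End_{\HH'}(\MM)=\bigoplus_{\chi\in\hat\Gamma}
T_{y_\chi}\circ\End_\HH(\MM).
\end{equation}
Restriction to $\HH'$ replaces $\uEnd(F)$ by $\pi^*\uEnd(F)$. By
(\ref{chpi}) charged objects remain charged, so $\MM$ is finite for $G'$.

Conversely, let $\MM'$ be finite for $G'$ and put
$\MM=\HH\ot_{\HH'}\MM'$. The central subgroup $\Gamma\subset G'$ acts on
$\HH'$ by bimodule autoequivalences. By Galois descent $\HH$ is the
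category of coinvariants, which coincides with that of invariants. Hence
$$\End_\HH(\MM)=\Fun_{\HH'}(\MM',\MM)=\End_{\HH'}(\MM')^\Gamma.$$
The equivariant objects of $\Vect^r$ form a finite product of module
categories over twisted group algebras of subgroups of $\Gamma$. By
Maschke's theorem this is again a finite power of $\Vect$. Finally,
$\uEnd(\delta_0\ot F)=\pi_*\uEnd(F)$, so $\MM$ has a charged object.
\end{proof}

\section{The algebra of a curve of genus three}

Fix $d\ge1$ and put $m=d+1$. Choose a non-hyperelliptic curve $C$ of
genus $3$ on which no divisor $m(p-q)$ with $p\ne q$ is principal. A
general curve will do. Indeed, a cover of $\mathbb P^1$ of genus $3$
which is totally ramified over $0$ and $\infty$ has at most six other
branch points, so such covers depend on at most five parameters. Let $Y$
be the quotient of the Jacobian of $C$ by a cyclic subgroup of order $m$.
Then $C$ embeds in $Y$; let $F$ be its ideal sheaf. Up to a line bundle,
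the pull-back of $F$ to the Jacobian is the secant sheaf of \cite{Ma}.

\begin{lem}\label{ext}
$\Hom(F,F)=\C$ and $\dim\Ext^1(F,F)=\dim\Ext^2(F,F)\le6$.
\end{lem}

\begin{proof}
We have $\mathcal Hom(F,F)=\OO_Y$ and $\mathcal Ext^1(F,F)=N_{C/Y}$. The
map $H^1(T_C)\to H^1(T_Y|_C)$ is dual to the multiplication
$H^0(\omega_C)^{\ot2}\to H^0(\omega_C^2)$, which is surjective by
Noether's theorem. So $h^0(N_{C/Y})=3$, and the local-to-global sequence
gives $\dim\Ext^1(F,F)\le 3+3$. Now use Serre duality.
\end{proof}

Let $(X_0,L_0)$ be $Y\times\hat Y$ with its standard biextension, and
let $B_0=\uEnd(F)$ for the representation $\D(Y)$. By Grothendieck
duality, $B_0$ is the direct image on $X_0$ of the family
$R\mathcal Hom(T_xF,F)[6]$.

\begin{lem}\label{det}
The complex $B_0$ has rank zero and ample determinant. The corresponding
positive endomorphism of $X_0$ is $2a$, where $a^2=-d$.
\end{lem}

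\begin{proof}
Let $\theta\in H^2(Y,\Q)$ be the class which pulls back to the principal
polarization. Thus $\int_Y\theta^3/6=1/m$. Use $\theta$ to identify
$\hat Y$ with $Y$ up to isogeny, and denote by $z,y,w$ the three
projections of $Y\times Y\times\hat Y$. For a complex linear combination
$u$ of them, let $\theta(u)$ be the pull-back of $\theta$, and put
$\theta(u,u')=\theta(u+u')-\theta(u)-\theta(u')$. The Poincar\'e bundle
has class $\theta(z,w)$.

Since $[C]=m\theta^2/2$ and $\chi(\OO_C)=-2$, we have
$$\ch(F)=1-m\frac{\theta^2}2+2m\frac{\theta^3}6
=\kappa e^{\alpha\theta}+\ov\kappa e^{\ov\alpha\theta},$$
where $\alpha=-1+\sqrt{-d}$ and $\kappa=\frac12(1+1/\sqrt{-d})$. Note
that $|\kappa|^2=m/4d$. By Riemann--Roch, the ordinary Chern character of
$B_0$ is a linear combination of the four integrals over $z$
$$\int\exp\bigl(-\beta\theta(z+y)-\theta(z,w)+\beta'\theta(z)\bigr),
\qquad\beta,\beta'\in\{\alpha,\ov\alpha\}.$$
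For $\beta=\beta'$ the exponent is
$-\beta\theta(y)-\theta(z,\beta y+w)$, so the integral lies in degrees
$\ge6$. The two terms with $\beta\ne\beta'$ have coefficient
$|\kappa|^2$. Completing the square, we find that their integrals are
$$\frac{(\beta'-\beta)^3}{m}\exp\left(-\frac{\beta\beta'\theta(y)
+\beta\theta(y,w)+\theta(w)}{\beta'-\beta}\right).$$
The constant terms cancel. As $(\beta'-\beta)^2=-4d$, we obtain
$$c_1(B_0)=2(d+1)\theta(y)-2\theta(y,w)+2\theta(w)
=2d\,\theta(y)+2\theta(w-y),$$
which is ample.

Let $E$ be the alternating form of $\theta$. In the coordinates $y$ and
$u=w-y$ the form of $L_0$ is $\pm(E(y,u')+E(y',u))$, and that of
$c_1(B_0)/2$ is $dE(y,y')+E(u,u')$. Therefore $a(y,u)=\pm(u,-dy)$.
\end{proof}

The biextension $P$ which defines the standard groupoid of $X_0$ need not
deform together with $L_0$. We therefore pull back by $\pi=[2]$, which
gives the groupoid $H(X_0,L_0^2)$ of the pair $(X_0,L_0^4)$. Regard
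$\D(Y)$ as its representation, and form the inner Homs
$$B=\uEnd(F),\qquad B^y=\uHom(F,T_yF)\quad(y\in X_0[2]).$$
Here $T_y$ refers to the original action, and $B^0=B$. Up to a line
bundle, $B$ is $\pi^*B_0$. So it has rank zero and $c_1(B)=4c_1(B_0)$.

\begin{lem}\label{seed}
(a) The category of $B$-bimodules is the direct sum of copies of $\Vect$
generated by the $B^y$. In particular, $\RHom_{B\text{-}B}(B,B)=\C$.

(b) If $K$ is $\delta_0$ or one of the $B^y$, then
$\Ext^{<0}(K,B^{y'})=0$ for all $y'$.

(c) The operator $\ch(B)$ has rank one.
\end{lem}

\begin{proof}
The functor $\uHom(F,-)$ is conservative by (\ref{inner}), since $\pi^*$
is conservative. So (a) follows from (\ref{up}) and Proposition
\ref{schr}(b). Part (c) follows from Proposition \ref{nec} and
$c_1(B)\ne0$.

For (b), recall that $\RHom(K,B^{y'})=\RHom(KF,T_{y'}F)$. For every $K'$
in $\HH(X_0,L_0)$ we have
$\pi_*\pi^*K'=\bigoplus_{u\in X_0[2]}T_uK'T_u^{-1}$. With (\ref{inner})
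this gives
$$B^yF=\bigoplus_u\RHom(F,T_u^{-1}F)[3]\ot T_uT_yF.$$
Thus in all cases $KF$ lies in degrees $\le0$, while $T_{y'}F$ is a
sheaf.
\end{proof}

\section{Existence of Schr\"odinger representations}

We keep the notation of Section 4. Deformations of $X_0$ over a local
Artin $\C$-algebra correspond to liftings of its Hodge filtration, and a
homomorphism lifts exactly when it respects the filtrations. So
$(X_0,L_0)$ has a universal deformation over the completed local ring $R$
of the isotropic Grassmannian $OG(6,12)$. This is a power series ring in
$15$ variables. Let $R_1$ be the quotient over which the polarization
given by $\det B$ also lifts. It classifies the $a$-stable isotropic
filtrations. Such a filtration is determined by its part in $W$, which
is an arbitrary subspace of rank $3$. Hence $R_1$ is a power series ring
in $9$ variables.

Over $R_1$ the deformation is a projective abelian scheme $\XX$ with a
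biextension $\mathcal L$. In all families below, convolution is defined
by the square of the deformed biextension.

\begin{prop}\label{formal}
The algebra $B$ extends to an algebra $\BB$ in perfect complexes on
$\XX$.
\end{prop}

\begin{proof}
Consider the simultaneous deformations of $(X_0,L_0)$ and of the algebra
$B$, and apply Theorem A(a) of the Appendix. We have
$\RHom(\delta_0,B)=\RHom(F,F)$ and $\RHom_{B\text{-}B}(B,B)=\C$. So the
tangent space $\mathfrak t^0$ and the obstruction space $\mathfrak t^1$
fit into an exact sequence
$$\mathfrak t^0\to\C^{15}\to\Ext^2(F,F)\to\mathfrak t^1\to0.$$
The determinant of a deformation of $B$ is a deformation of $\det B$.
Therefore the classifying map of every simultaneous deformation factors
through $R_1$. In particular, the image of $\mathfrak t^0$ lies in the
tangent space $\C^9$ of $R_1$. But $\dim\Ext^2(F,F)\le6$ by Lemma
\ref{ext}. It follows that this image is all of $\C^9$ and that
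$\mathfrak t^1=0$.

Thus every simultaneous deformation lifts along any small extension of
Artin rings. Using the action of $\mathfrak t^0$ on the liftings, we can
prescribe the lifting of its classifying map from $R_1$. We obtain a
compatible system of algebras over the rings $R_1/\mathfrak m^j$. It
comes from an algebra on $\XX$ by the Grothendieck existence theorem for
perfect complexes \cite[Ch.~8]{SAG}.
\end{proof}

\begin{prop}\label{open}
There is a nonempty open subset of $\DD_d$ each point of which is the
period of a pair with a finite representation.
\end{prop}

\begin{proof}
{\it Step 1: bimodules over $R_1$.} By Lemma \ref{seed}(a), Theorem A(b)
and the existence theorem, each $B^y$ extends to a $\BB$-bimodule
$\BB^y$ which is perfect on $\XX$. We take $\BB^0=\BB$. For a perfect
complex $K$ on $\XX$, the complex
$\RHom_{\BB\text{-}\BB}(\BB*K*\BB,\BB^y)=\RHom(K,\BB^y)$ is perfect over
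$R_1$. So there is a canonical map
\begin{equation}\label{eps}
\BB*K*\BB\to\bigoplus_y\RHom(K,\BB^y)^\vee\ot_{R_1}\BB^y.
\end{equation}
It is an isomorphism on the closed fibre by Lemma \ref{seed}(a), and
hence everywhere.

{\it Step 2: spreading out.} The ring $R_1$ is a completed local ring of
the moduli scheme of polarized abelian sixfolds with a level structure
and an endomorphism. Let $U$ be a smooth irreducible affine
neighbourhood of the corresponding point, on which the period map to
$\DD_d$ is \'etale. The following finitely many data descend to a
finitely generated $\OO(U)$-subalgebra of $R_1$: the complexes $\BB^y$,
the unit and product of $\BB$, the algebra axioms in the homotopy
category, and the isomorphisms (\ref{eps}) for $K=\delta_0$ and
$K=\BB^{y'}$. Let $U'$ be the spectrum of this subalgebra. It is
irreducible, dominates $U$, and has a point where the data are those of
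Section 4. Replacing $U'$ by a neighbourhood of that point, we may assume
that Lemma \ref{seed}(b) holds for the fibres $B_t^y$ at all
$t\in U'(\C)$. Write $B_t=B^0_t$.

Then the complexes $\RHom(K,B_t^y)^\vee$ occurring in (\ref{eps}) lie in
degrees $\le0$. From $B_t^{*j}=B_t*B_t^{*(j-2)}*B_t$ we see by induction
that for $j\ge1$ the power $B_t^{*j}$ is a sum of objects $B^y_t[i]$ with
$i\ge0$. Hence $\Ext^{<0}(B_t^{*j},B_t)=0$ for all $j\ge0$. By Theorem
A(c), $B_t$ is an algebra in $\HH_t=\HH(X_t,L_t^4)$. Let $\MM_t$ be the
representation formed by its right modules. The free module is compact,
and its inner endomorphism algebra is $B_t$.

{\it Step 3: intertwining functors.} Choose a perfect complex $Q$ on the
family over $U$ which generates the derived category of each fibre, for
example $\bigoplus_{j=0}^6\OO(j)$ with $\OO(1)$ relatively very ample.
The category $\End_{\HH_t}(\MM_t)$ of $B_t$-bimodules has the compact
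generator $B_t*Q*B_t$. Its graded endomorphism algebra
$$E_t=\Ext^*(Q,B_t*Q*B_t)$$
depends only on the algebra structure in the homotopy category.

Over $R_1$ the endomorphisms of the free bimodule act on the complexes
$\RHom(Q,\BB^y)$. The resulting map to the product of their endomorphism
algebras is obtained by applying $\RHom(Q,-)$ to (\ref{eps}) for $K=Q$.
So it is an isomorphism. Over the fraction field of $R_1$ we thus get a
product of matrix algebras. Hence the algebra at the generic point of
$U'$ is separable, and $E_t$ is semisimple for all $t$ in a dense open
subset of $U'$. For these $t$ the generator splits into shifts of
finitely many mutually orthogonal objects with $\Ext^*=\C$. Therefore
$\End_{\HH_t}(\MM_t)\simeq\Vect^r$.

{\it Step 4: the central charge.} The classes $c_t=\ch(B_t)$ form a flat
section over the connected space $U'(\C)$. By Lemma \ref{seed}(c) they
are operators of rank one. Take a small ball in $U'(\C)$ on which Step 3
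applies and the period map is a submersion. On this ball $c_t=c$ is
constant, and $c$ commutes with all $I$ in an open subset of $\DD_d$. By
(D2) it commutes with $\mathfrak{sl}(W)$. Its image is therefore a line
in $\Omega\oplus\ov\Omega$. Since $V$ is split, $S$ has a real
structure, and this line is real. So it is not $\ov\Omega$, and
$\Pi_ac\ne0$. Thus $\MM_t$ is finite for all $t$ in the ball.
\end{proof}

\begin{thm}\label{main}
Every balanced symplectic pair $(X,L)$ with $\dim X\le6$ has a
Schr\"odinger representation, unique up to equivalence. If $\dim X=6$,
its central charge is nonzero.
\end{thm}

\begin{proof}
Uniqueness is Proposition \ref{schr}(b). Let $\dim X=6$. By Proposition
\ref{weil} the period of $X$ lies in $\DD_d$ for some $d$. By (D1) a
rational isometry moves it into the open set of Proposition \ref{open}.
Intersecting the two lattices, we obtain a pair with isogenies both to
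$(X,L)$ and to a pair which has a finite representation. By Proposition
\ref{isog}, $(X,L)$ has a finite representation. Now apply Proposition
\ref{extract}.

If $\dim X=2n<6$, choose an abelian variety $A$ of dimension $3-n$. The
balanced sixfold $X\times A\times\hat A$ has a Schr\"odinger
representation $\CC'$. It is a Morita equivalence between
$\HH(X,L)\ot\End(\D(A))$ and $\Vect$. Hence the compactly generated
category $\D(A)^\vee\ot_{\End(\D(A))}\CC'$ is a Morita equivalence between
$\HH(X,L)$ and $\Vect$, that is, a Schr\"odinger representation.
\end{proof}

\begin{thm}\label{class}
The map $\CC\mapsto\Aut^0(\CC)$, taken with its commutator biextension,
is a bijection from equivalence classes of noncommutative abelian
threefolds with nonzero central charge to isomorphism classes of
balanced symplectic abelian sixfolds.
\end{thm}

\begin{proof}
The map is well defined by Propositions \ref{schr}(c) and \ref{nec}. It
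is bijective by Theorem \ref{main}.
\end{proof}

\begin{cor}
Let $k=\Q(\sqrt{-d})$. There are smooth and proper $3$-Calabi--Yau
categories $\CC_I$, indexed by $I\in\DD_d$, such that $\Aut^0(\CC_I)$ is
an abelian sixfold of Weil type with period $I$. Each equivalence class
occurs at most countably often. For very general $I$, the category
$\CC_I$ is not the twisted derived category of a smooth proper variety.
\end{cor}

\begin{proof}
Let $\mathfrak d$ be the different of $k$. The trace of the hyperbolic
Hermitian form is even and unimodular on the lattice
$\OO_k^3\oplus(\mathfrak d^{-1})^3$. So each $I$ defines a symplectic
abelian sixfold $X_I$. Its Hodge group lies in the special unitary
group, so $X_I$ is balanced by Lemma \ref{bal}. Let $\CC_I$ be its
Schr\"odinger representation. By (D2), for very general $I$ the algebra
$\End(X_I)_\Q$ commutes with $\mathfrak{su}(3,3)$. It is then equal to
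$k$, and $X_I$ is simple. Apply parts (a), (c) and (d) of Proposition
\ref{schr}.
\end{proof}

\begin{rem}
The class $c$ of Step 4 is invariant under $SU(3,3)$. It is not invariant
under the centre of $U(3,3)$, which fixes no real line in
$\Omega\oplus\ov\Omega$. Hence it has a nonzero Weil component, and we
recover Markman's theorem \cite{Ma}. The same reasoning applies to a
charged object in any dimension. It is natural to conjecture that {\it
every balanced symplectic abelian variety has a Schr\"odinger
representation with nonzero central charge}. By Proposition \ref{nec}
this would be the best possible statement. It would imply that the Weil
classes are algebraic on all abelian varieties of split Weil type for an
imaginary quadratic field.
\end{rem}

\bigskip
\centerline{\bf Appendix. Deformations of convolution algebras}
\bigskip

Here we derive from \cite{HA} and \cite{SAG} the formal facts used in
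Section 5. Let $R$ be a power series ring over $\C$ with tangent space
$\mathfrak t_R$. Let $\XX$ be a formal abelian scheme over $R$ with a
biextension, which defines convolution. Algebras and bimodules are
understood in the homotopy coherent sense and are assumed to be perfect
as complexes.

\begin{thmA}
Let $B$ be an algebra on the closed fibre, and let $\mathrm{Der}$ be the
cone of $\RHom_{B\text{-}B}(B,B)\to\RHom(\delta_0,B)$.

(a) Consider the functor which assigns to a local Artin algebra $A$ the
classes of pairs consisting of a local homomorphism $R\to A$ and a
deformation of $B$ to $\XX_A$. It has a tangent space $\mathfrak t^0$
and a complete obstruction space $\mathfrak t^1$, with an exact sequence
$$0\to H^1(\mathrm{Der})\to\mathfrak t^0\to\mathfrak t_R\to
H^2(\mathrm{Der})\to\mathfrak t^1\to0.$$

(b) Given a deformation of $B$, the obstructions to deforming a
$B$-bimodule $K$ along with it lie in $\Ext^2_{B\text{-}B}(K,K)$.

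(c) Let $B'$ be an algebra in the homotopy category of $\HH$. If
$\Ext^{<0}(B'^{*j},B')=0$ for all $j\ge0$, then $B'$ comes from an
algebra in $\HH$.
\end{thmA}

\begin{proof}
(a) The same definition gives a space $\mathcal F(A)$ for every derived
local Artin algebra $A$. The category of perfect complexes on $\XX_A$
takes fibre products along surjections to fibre products of monoidal
categories \cite[\S16.2]{SAG}, and the formation of algebras commutes
with limits. So $\mathcal F$ is a formal moduli problem. Put
$\mathfrak t^i=\pi_0\mathcal F(\C\oplus\C[i])$. Every small extension is
a pull-back of $\C\to\C\oplus\C[1]$. Hence $\mathfrak t^1$ is a complete
obstruction space and $\mathfrak t^0$ acts transitively on liftings,
compatibly with the map $\mathcal F\to\operatorname{Spf}R$.

Let $\mathcal F_0$ be the closed fibre of this map. The loop space of
$\mathcal F_0(\C\oplus\C[i])$ is the space of algebra sections of the
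split square-zero extension $B\oplus B[i]\to B$. By
\cite[\S\S7.3.4--7.3.5]{HA} it is the space of bimodule maps from the
fibre of $B*B\to B$ to $B[i]$. Since
$\RHom_{B\text{-}B}(B*B,B)=\RHom(\delta_0,B)$, the tangent complex of
$\mathcal F_0$ is $\mathrm{Der}[1]$. Our sequence is the long exact
sequence of the tangent complexes of
$\mathcal F_0\to\mathcal F\to\operatorname{Spf}R$.

(b) The argument is the same. The loop space is now the space of
bimodule maps $K\to K[i]$.

(c) The spaces $\operatorname{Map}(B'^{*j},B')$ are discrete. Hence the
non-symmetric endomorphism operad of $B'$ coincides with its endomorphism
operad in the homotopy category. An algebra structure is a map from the
associative operad to this operad.
\end{proof}

\end{document}
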